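\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\begin{document}
\title[Positive curvature on CR manifolds]{Positive curvature on CR manifolds, the CR Frankel conjecture and the first eigenvalue of the Kohn Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

All pseudohermitian manifolds $(M,\theta)$ in this paper are closed, strictly pseudoconvex and of dimension $2m+1\geq5$. Tensors are written in a unitary frame $\{T_\alpha\}$ of $T^{1,0}M$, so that $d\theta=i\sum\theta^\alpha\wedge\overline{\theta^\alpha}$. The Tanaka--Webster curvature has the symmetries of a K\"ahler curvature tensor, and we view it as the Hermitian form
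\[
R(v)=R_{\alpha\overline\beta\gamma\overline\delta}\,v^{\alpha\gamma}\overline{v^{\beta\delta}}
\]
on symmetric tensors $v$. The bisectional curvature $R(X,\overline X,Y,\overline Y)$ is its value on the symmetric product of $X$ and $Y$, so it is positive if $R>0$. The unit sphere $\Sp^{2m+1}$ with $\theta_0=i\db|z|^2$ has curvature $I$, where $I(v)=2|v|^2$, and $Ric=m+1$.

Let $\lambda_1\leq\lambda_2\leq\cdots$ be the positive eigenvalues of the Kohn Laplacian $\square_b=\db_b^*\db_b$ on functions, repeated according to multiplicity. Li, Son and Wang \cite{LSW} established the equality case of the following theorem. The inequality comes from the work of Chanillo, Chiu and Yang \cite{CCY} and of Chang and Wu \cite{CW}; for dimension three see also \cite{CY}.

\begin{theorem}\label{LSW}
If $Ric\geq m+1$, then $\lambda_1\geq m$. Equality holds only for $(\Sp^{2m+1},\theta_0)$.
\end{theorem}

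No assumption on the torsion is made here. This raises the question of how far positive curvature, by itself, determines a CR manifold. If the torsion vanishes, the answer is as in K\"ahler geometry. Positive Ricci curvature forces the fundamental group to be finite, and He and Sun \cite{HS} extended the theorem of Mori \cite{Mo} and Siu--Yau \cite{SY} by showing that a simply connected Sasakian manifold with positive bisectional curvature is a weighted sphere. The CR Frankel conjecture (see \cite{CCKL}) predicts that a simply connected $M$ with positive bisectional curvature is the sphere, whatever its torsion. Positivity survives small deformations of the CR structure, so the substance of this prediction is topological.

We show that the conjecture is false in every dimension $2m+1\geq5$, and that positive Ricci curvature occurs on the boundary of every Stein domain, up to isotopy. By a \emph{$k$-handlebody} in a manifold $V$ we mean a compact smoothly bounded domain which is obtained from a ball by attaching handles of index between $1$ and $k$.

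\begin{theorem}\label{bis}
Let $V$ be a complex manifold of dimension $m+1\geq3$. Every $2$-handlebody in $V$ is isotopic to a strictly pseudoconvex domain whose boundary has a pseudohermitian structure with $R>0$, and hence with positive bisectional curvature.
\end{theorem}

\begin{corollary}\label{frankel}
For each $m\geq2$, the following are realized by compact strictly pseudoconvex hypersurfaces of $\C^{m+1}$ with positive bisectional curvature:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item the simply connected manifold $\Sp^2\times\Sp^{2m-1}$, and the connected sum of any number of copies of it;
\item any finitely presented group, as the fundamental group.
\end{enumerate}
\end{corollary}

A Stein domain of dimension $m+1$ is an $(m+1)$-handlebody, so the next theorem applies to all of them.

\begin{theorem}\label{ric}
Let $V$ be as above and let $\varepsilon>0$. Every $(m+1)$-handlebody in $V$ is isotopic to a strictly pseudoconvex domain whose boundary has a pseudohermitian structure with positive Ricci curvature, positive holomorphic sectional curvature, and bisectional curvature greater than $-\varepsilon$ times the scalar curvature.
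\end{theorem}

These structures can be made almost extremal for Theorem \ref{LSW}. Thus the rigidity in that theorem has no topological stability, even if one assumes the stronger bound $R>I$ and controls any finite number of eigenvalues.

\begin{theorem}\label{eig}
Given $\varepsilon>0$ and an integer $n_0$, one can arrange that $R>I$ in Theorem \ref{bis}, that $Ric>m+1$ in Theorem \ref{ric}, and in both cases that
\[
\lambda_j\leq\lambda_j(\Sp^{2m+1},\theta_0)+\varepsilon\qquad(1\leq j\leq n_0).
\]
In particular $m<\lambda_1\leq m+\varepsilon$.
\end{theorem}

All of this follows from a surgery theorem, which is our main result. For a complex symmetric bilinear form $B$ we write $\|B\|$ for its operator norm and put
\[
R_B(v)=2|v|^2-|B_{\alpha\gamma}v^{\alpha\gamma}|^2 .
\]

\begin{theorem}\label{main}
Let $W$ be a compact strictly pseudoconvex domain in a complex manifold $V$ of dimension $m+1\geq3$. Let $D\subset V\setminus\operatorname{Int}W$ be a totally real $k$-disc which meets $M=\partial W$ transversally along its boundary $\Lambda$, and suppose that $\Lambda$ is tangent to the contact distribution. Let $\cC$ be an open convex $U(m)$-invariant cone of K\"ahler curvature tensors such that either
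\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $R_B\in\cC$ whenever $\|B\|\leq1$, or
\item $k\leq2$ and $\cC=\{R>0\}$.
\end{enumerate}
Suppose that $\kappa\geq0$ and that $M$ has a pseudohermitian structure $\theta$ with $R-\kappa I\in\cC$ everywhere. Then for each neighborhood $U$ of $\Lambda$ in $M$ there are a strictly pseudoconvex domain $W'$, isotopic to $W$ with a handle attached along $D$, and a pseudohermitian structure $\theta'$ on $M'=\partial W'$ with $R'-\kappa I\in\cC$ everywhere, such that $M\setminus U\subset M'$ and $\theta'=\theta$ on $M\setminus U$.
\end{theorem}

Theorem \ref{main} is modelled on the surgery theorem of Gromov--Lawson \cite{GL} and Schoen--Yau \cite{ScY} for scalar curvature, and on its extension to cones of curvature tensors by Hoelzel \cite{Ho}. Strictly pseudoconvex handles, without any control of the curvature, are due to Eliashberg \cite{E}. In CR geometry, positivity of the Yamabe constant was known to be preserved by connected sums and $1$-handles \cite{Wa, CCH, Di}; this concerns the scalar curvature only.

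The curvature of a hypersurface involves four derivatives of its defining function, and it is hard to control along the usual handles. We shape the handle by the real part of a holomorphic function of one variable. This leaves the complex Hessian of the defining function essentially unchanged, and the curvature is then governed by a quadratic form which can be estimated by the Cauchy--Schwarz inequality. For $2$-handles the estimate is exactly borderline, and a conformal change supplies the missing positivity. A thin round tube about a totally real $k$-plane with $k\geq3$ has a zero bisectional curvature at every point. We do not know whether the restriction on the index in Theorem \ref{bis} is necessary.

Section 2 contains the curvature formulas that we need, and Section 3 the linear algebra of the handles. In Section 4 we compare eigenvalues and deduce the other results from Theorem \ref{main}, whose proof occupies Section 5.

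\section{Preliminaries}

Let $\Psi$ be strictly plurisubharmonic near a regular level set $M=\{\Psi=0\}$. We give $M$ the contact form $\theta=i\db\Psi|_M$, and we use the K\"ahler metric $g_{j\overline l}=\Psi_{j\overline l}$, with $|X|^2=g_{j\overline l}X^j\overline{X^l}$ and curvature $K$. Real tangent vectors are identified with their $(1,0)$-parts. The $(2,0)$-part of the covariant Hessian is denoted by $\nabla^2$. Put
\[
H=\ker\partial\Psi=T^{1,0}M,\qquad B=\nabla^2\Psi|_H,\qquad \tau=|\partial\Psi|^{-2}.
\]
Let $\xi$ be the $(1,0)$-vector orthogonal to $H$ with $\xi\Psi=1$, so that $|\xi|^2=\tau$. The following Gauss equation goes back to Webster \cite{We}; see also Son \cite{So}.

\begin{proposition}\label{gauss}
The curvature of $(M,\theta)$ is $R=K|_H+\tau R_B$.
\end{proposition}

\begin{proof}
The Reeb field is $T=i(\xi-\overline\xi)$. Let $\nabla$ be the Levi-Civita connection and $\nabla^H$ its projection to $H$. The Tanaka--Webster connection is the metric connection whose derivatives of a section $Y$ of $H$ along $\overline X$ ($X\in H$) and along $T$ are the $H$-components of $[\overline X,Y]$ and $[T,Y]$. The $H$-component of $\nabla_Y\xi$ is $\tau Y$, because $\Psi_{j\overline l}=g_{j\overline l}$. Hence the Tanaka--Webster connection is $\nabla^H-i\tau\theta$. The components of $\nabla_XY$ and $\nabla_{\overline X}Y$ orthogonal to $H$ are $-B(X,Y)\xi$ and $-\langle Y,X\rangle\xi$. The Gauss equation for the subbundle $H$ therefore gives
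\[
R^H(X,\overline X,Y,\overline Y)=K(X,\overline X,Y,\overline Y)-\tau|B(X,Y)|^2+\tau|\langle X,Y\rangle|^2 .
\]
The term $-i\tau\theta$ adds $\tau|X|^2|Y|^2$. A K\"ahler curvature tensor is determined by its bisectional curvatures, so the formula follows.
\end{proof}

For a Hermitian form $F$ on $H$ write $F[v]=F_{\alpha\overline\beta}v^{\alpha\gamma}\overline{v^{\beta\gamma}}$.

\begin{proposition}\label{conf}
Let $f$ be a real function near $M$. In the frame $e^{-f}T_\alpha$, the curvature $\widetilde R$ of $e^{2f}\theta$ is given by
\[
e^{2f}\widetilde R(v)=R(v)-4F[v]-8|\partial_bf|^2|v|^2,
\]
where $F(X,\overline X)=2\partial\db f(X,\overline X)-2\Re(\xi f)|X|^2$.
\end{proposition}

\begin{proof}
By the previous proof, $F_{\alpha\overline\beta}=f_{\alpha,\overline\beta}+f_{\overline\beta,\alpha}$ in terms of Tanaka--Webster derivatives. The trace of the asserted identity is the transformation law for the Ricci tensor \cite[\S2]{Lee}, namely that $e^{2f}\widetilde{Ric}=Ric-(m+2)F-\operatorname{tr}F-4(m+1)|\partial_bf|^2$. Its trace-free part is the invariance of the Chern--Moser tensor \cite{We}.
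\end{proof}

\begin{lemma}\label{small}
Any pseudohermitian structure on the boundary of a compact strictly pseudoconvex domain is induced by strictly plurisubharmonic defining functions for which $\sup_M\|B\|$ is arbitrarily small.
\end{lemma}

\begin{proof}
Take a defining function $\Phi$ inducing $\theta$. The functions $\widetilde\Phi=\Phi+A\Phi^2$ also induce $\theta$, and are strictly plurisubharmonic near $M$ for large $A$. So we may assume that $\Phi$ is. At a point of $M$, in normal coordinates for $g$ and for $X,Y\in H$, we have
\[
\widetilde g_{j\overline l}=g_{j\overline l}+2A\Phi_j\Phi_{\overline l},\qquad \widetilde\Phi_{XY}=B(X,Y),\qquad \widetilde\Phi_{XY\overline l}=2A\,B(X,Y)\Phi_{\overline l}.
\]
It follows that $\widetilde B=B/(1+2A|\partial\Phi|^2)$.
\end{proof}

We shall also use the following consequence of Gromov's $h$-principles, due to Eliashberg \cite{E}; see \cite[Lemma 3.1]{FS} and \cite[Chapter 7]{CE}.

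\begin{lemma}\label{hp}
Let $W$ be a compact strictly pseudoconvex domain in a complex manifold $V$ of dimension $m+1\geq3$, and let $1\leq k\leq m+1$. An embedded $k$-disc in $V\setminus\operatorname{Int}W$ which meets $\partial W$ transversally along its boundary is isotopic, through such discs, to a totally real disc whose boundary is tangent to the contact distribution.
\end{lemma}

\section{The model tensors}

Write vectors in $\C^{m+1}=\C^k\times\C^{m+1-k}$ as $X=(X',X'')$, let $e_1,\dots,e_k$ be the standard basis of $\R^k\subset\C^k$, and let a dot denote the complex bilinear product. Put
\[
q(X)=2|\Im X'|^2+|X''|^2=|X|^2-\Re(X'\cdot X').
\]
At a point $P=(iy,z'')$, $y\in\R^k$, the $(1,0)$-differential of $q$ is
\[
\ell(X)=-2i\,y\cdot X'+\overline{z''}\cdot X''.
\]
A \emph{model} consists of such a point $P$, a complex number $\zeta$ with $|\zeta|=1$ and $\Re\zeta=q(P)$, a number $b\in[0,\frac12]$, and a nonzero covector $\nu=\mu\ell-\mu'dz_1$ with $\mu,\mu'\in\C$. It determines the hyperplane $H=\ker\nu$ and the form
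\begin{equation}\label{model}
B(X,X)=-X'\cdot X'-\frac{2b}{\zeta}\,\ell(X)^2,\qquad X\in H .
\end{equation}

\begin{lemma}\label{alg}
For every model, $\|B\|\leq1$ and $B$ has rank at most $k$. Hence $R_B>0$ if $k=1$, and $R_B\geq0$ if $k=2$.

Suppose that $k=2$ and $R_B(v)=0$ with $v\neq0$. Then $v$ is a multiple of $X_1\otimes X_1+X_2\otimes X_2$, where $X_1,X_2\in H$ are orthonormal and their real span contains $e_2$; moreover $y_2=0$. If in addition $\mu'=0$, then this span is $\R^2$ and $y=0$.
\end{lemma}

\begin{proof}
If $\mu\neq0$, then $\ell$ is a multiple of $dz_1$ on $H$; if $\mu=0$, then $dz_1$ vanishes on $H$. In both cases $B$ has rank at most $k$. Consider the real quadratic form
\[
Q(X)=|X|^2+\Re B(X,X)=q(X)-2b\Re\big(\ell(X)^2/\zeta\big)
\]
on $H$. If $P=0$, then $Q=q$. If $P\neq0$, we use the identity
\[
\frac{(\Re\ell)^2}{\Re\zeta}-\Re\frac{\ell^2}{\zeta}=\frac{(\Im(\ell\overline\zeta))^2}{\Re\zeta}
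\]
and the fact that $\Re\ell(X)$ is the polar form of $q$ evaluated on $(P,X)$. They give
\[
Q(X)\geq q(X)-2b\,\frac{(\Re\ell(X))^2}{q(P)}\geq0
\]
by the Cauchy--Schwarz inequality. So $Q\geq0$, and $Q(X)=0$ implies $X\in\R^k\oplus\R P$. Multiplying $X$ by unit complex numbers, we get $|B(X,X)|\leq|X|^2$, that is, $\|B\|\leq1$. The squared Hilbert--Schmidt norm of $B$ is thus at most $k$, which gives the signs of $R_B$.

Now let $k=2$ and $R_B(v)=0$. Then $B$ has two singular values equal to $1$. In a suitable unitary basis $X_\alpha$ of $H$ we have $B=-(X^1)^2-(X^2)^2$, the tensor $v$ is as stated, and the null space $N$ of $Q$ is the real span of $X_1,X_2$.

If $\mu'=0$, then $\ell=0$ on $H$, so $Q=q$ and $N=\R^2\subset\ker\ell$. Hence $y=0$. If $b=0$ or $P=0$, then again $N=\R^2$. From $\nu(e_1)=0$ we see that $\mu\neq0$, and then $\nu(e_2)=0$ gives $y_2=0$. In the remaining case, $N\subset\R^2\oplus\R P$ contains a nonzero vector $X\in\R^2$, and $0=Q(X)=8b\,q(P)(y\cdot X)^2$. Thus $\ell(X)=0$, and $\nu(X)=0$ with $\mu'\neq0$ shows that $X$ is a multiple of $e_2$. Hence $e_2\in N$ and $y_2=0$.
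\end{proof}

A nonnegative quadratic form $S$ on $\R^k$ extends to a Hermitian form in $X'$, so $S[v]$ is defined and nonnegative.

\begin{lemma}\label{gain}
Let $k=2$. Consider a compact family of pairs formed by a model and a nonzero nonnegative quadratic form $S$ on $\R^2$, such that for each pair either $S(y)=y_2^2$ or $\mu'=0$. Let $c,C>0$. Then for every sufficiently small $\eta>0$ there is $c_\eta>0$ such that
\[
R_B(v)+\eta\big(c\,S[v]-C\sqrt{S(y)}-C\eta\big)\geq c_\eta
\]
for all pairs in the family and all $v$ with $|v|=1$.
\end{lemma}

\begin{proof}
By Lemma \ref{alg}, $S(y)=0$ and $S[v]>0$ wherever $R_B(v)=0$. So $cS[v]-C\sqrt{S(y)}$ has a positive lower bound on a neighborhood of this compact set. Outside the neighborhood, $R_B(v)$ has a positive lower bound.
\end{proof}

\section{The eigenvalue estimate}

Since $m\geq2$, the positive spectrum of $\square_b$ is discrete, with finite multiplicities and smooth eigenfunctions \cite[\S3]{LSW}. Its kernel $\mathcal H$, the space of $L^2$ CR functions, is infinite dimensional and changes under surgery. This has to be taken into account in the min-max principle.

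\begin{proposition}\label{minmax}
Let $\Lambda\subset M$ be a closed submanifold of codimension at least $3$. Given $\varepsilon>0$ and $n_0$, there is a neighborhood $U$ of $\Lambda$ such that every pseudohermitian manifold $M'$ containing $(M\setminus U,\theta)$ satisfies $\lambda_j(M')\leq\lambda_j(M)+\varepsilon$ for $j\leq n_0$.
\end{proposition}

\begin{proof}
By the assumption on the codimension, there are smooth functions $0\leq\chi\leq1$, vanishing near $\Lambda$, for which $\|1-\chi\|+\|d\chi\|$ is arbitrarily small; the norms are those of $L^2(M)$. Below, $o(1)$ refers to this limit. Choose $U$ with closure disjoint from the support of $\chi$.

Let $E_j$ be the span of the first $j$ eigenfunctions of $M$ with positive eigenvalue. A function $f\in E_j$ with $\|f\|=1$ can be written as $\db_b^*\beta$, where $\beta=\db_b\square_b^{-1}f$ is smooth. Both $\chi f$ and $f_1=\db_b^*(\chi\beta)$ extend by zero to $M'$, and $f_1$ is orthogonal to $\mathcal H(M')$. Both are within $o(1)$ of $f$ in $L^2(M)$. So the component of $\chi f$ orthogonal to $\mathcal H(M')$ has norm at least
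\[
|\langle\chi f,f_1\rangle|/\|f_1\|=1-o(1).
\]
Its energy is $\|\db_b(\chi f)\|^2\leq\lambda_j(M)+o(1)$. These estimates are uniform in $f$ and independent of $M'$. The min-max principle on $\mathcal H(M')^\perp$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{bis}, \ref{ric} and \ref{eig}]
For Theorem \ref{bis} take $\cC=\{R>0\}$. For Theorem \ref{ric} let $\cC$ be the open convex cone defined by the three inequalities in its statement. If $\|B\|\leq1$, then $R_B$ has Ricci curvature at least $m$, holomorphic sectional curvature at least $1$ and nonnegative bisectional curvature. So the second cone satisfies (a). Both cones contain $I$.

Fix $\kappa<1$ close to $1$. After an isotopy, the initial ball of the handlebody is the unit ball of a holomorphic chart. We give its boundary the form $\theta_0$, for which $R-\kappa I\in\cC$. Suppose that the union of the ball and some of the handles has been moved onto a strictly pseudoconvex domain with $R-\kappa I\in\cC$ on its boundary. Lemma \ref{hp} moves the core of the next handle to a disc to which Theorem \ref{main} applies. Its boundary has codimension at least $m+1\geq3$, so by Proposition \ref{minmax} the first $n_0$ eigenvalues increase as little as we wish.

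After finitely many steps the whole handlebody has been treated. Replacing $\theta$ by $\kappa\theta$ divides the curvature and the eigenvalues by $\kappa$, so that $R-I\in\cC$. This proves all the assertions; the strict inequality $\lambda_1>m$ follows from Theorem \ref{LSW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{frankel}]
A boundary connected sum of copies of $\Sp^2\times D^{2m}$ is a $2$-handlebody in $\C^{m+1}$. So is a regular neighborhood of a presentation complex of a given group, embedded in $\C^{m+1}$. The complex has codimension at least $4$, so the boundary of this neighborhood has the given fundamental group. Now apply Theorem \ref{bis}.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Normal form along the core}
Let $\Phi$ be a strictly plurisubharmonic defining function inducing $\theta$, and write $B_\Phi$ for its form $B$. By Lemma \ref{small} we may assume that $\|B_\Phi\|$ is smaller than a constant depending only on $\cC$, which will be specified in \S\ref{curv}.

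A constant multiple $Z$ of the gradient of $\Phi$ satisfies $\iota_Zdd^c\Phi=d^c\Phi$. Thus $d^c\Phi(Z)=0$ and $\mathcal L_Zd^c\Phi=d^c\Phi$. Since $d^c\Phi$ vanishes on $\Lambda$, it vanishes on the $k$-manifold $L_0$ swept out by $\Lambda$ under the flow of $Z$, and so does $dd^c\Phi$.

Along $\Lambda$, the tangent spaces of $D$ and $L_0$ are each spanned by $T\Lambda$ and an outward pointing vector. Any such vector, together with $T\Lambda$, spans a totally real space. We can therefore interpolate between $D$ and $L_0$ in a thin collar of $\Lambda$, using a cutoff which is slowly varying in $\log\Phi$, and remain totally real. After this isotopy $D$ agrees with $L_0\cap\{\Phi\geq0\}$ near $\Lambda$. Let $L$ be the union of $D$ and a short piece of $L_0$ inside $W$.

\begin{lemma}\label{nf}
There are a real function $\Phi_0$ near $D$ and a complex function $w$ near $\Lambda$ with the following properties.
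\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\Phi_0$ and $d\Phi_0$ vanish on $L$. At each $p\in L$ the quadratic Taylor polynomial of $\Phi_0$ is $q$, in complex linear coordinates for which $T_pL=\R^k$.
\item $w$ is real on $L$, and $\db w$ vanishes to infinite order along $L$.
\item $\Phi=\Phi_0-\Re w$ near $\Lambda$, and for $p$ near $\Lambda$ the coordinates in {\rm(i)} can be chosen so that $\partial w=c_0\,dz_1$ at $p$, with $c_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a function almost holomorphic if its $\db$ vanishes to infinite order along $L$. Smooth functions on the totally real manifold $L$ have almost holomorphic extensions \cite{HW}, and locally there are almost holomorphic coordinates in which $L=\{\Im z'=0,\ z''=0\}$. In such coordinates near a point of $\Lambda$, put
\[
w=w_0+\sum w_jz''_j+\sum w_{jl}z''_jz''_l,
\]
with almost holomorphic coefficients depending on $z'$. Take $w_0=-\Phi$ and $w_j=-2\,\partial\Phi/\partial z_j''$ on $L$. Since $d^c\Phi$ vanishes on $L$, the function $\Phi_0=\Phi+\Re w$ vanishes on $L$ together with its differential.

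The quadratic part of $\Phi_0$ at $p$ is $|X|^2+\Re\nabla^2\Phi_0(X,X)$, and $T_pL$ lies in its kernel. Hence $\nabla^2\Phi_0(Y,X)=-\langle X,Y\rangle$ for $Y\in T_pL$. The K\"ahler form vanishes on $L$, so there are unitary coordinates with $T_pL=\R^k$. In these,
\[
\nabla^2\Phi_0(X,X)=-X'\cdot X'+B''(X'',X'')
\]
for some form $B''$. We choose the $w_{jl}$ so that $B''=0$. The resulting local functions $w$ all have the same $2$-jet along $L$, and we patch them by an almost holomorphic partition of unity. On $L$ we have $\partial w=-2\partial\Phi$, and the gradient of $\Phi$ is tangent to $L$. This gives (iii).

Finally, extend the Hermitian metric to $TV|_L$ in such a way that its K\"ahler form vanishes on $TL$. This is a convex condition, and it can be met locally because $L$ is totally real. The metric determines a form $q$ at each point of $L$. Take a function with these quadratic Taylor polynomials and patch it with $\Phi_0$.
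\end{proof}

The function $\Phi_0$ is strictly plurisubharmonic near $L$, and $d=\sqrt{\Phi_0}$ is comparable to the distance from $L$. Write a nearby point as $\exp_pP$, with $p\in L$ and $P=(iy,z'')$ normal to $L$, and identify tangent spaces by parallel transport. Then
\begin{equation}\label{taylor}
\begin{gathered}
\Phi_0=q(P)+O(d^3),\qquad \partial\Phi_0=\ell+O(d^2),\\
\nabla^2\Phi_0(X,X)=-X'\cdot X'+O(d)|X|^2,\\
\partial w=c_0\,dz_1+O(d),\qquad |\Im w|\leq Cd .
\end{gathered}
\end{equation}

Three small parameters will be chosen, in the order $\eta$, $\gamma$, $\delta$. The constants $c$, $C$ and those implied by $O(\cdot)$ and $\asymp$ do not depend on them. The symbol $o(1)$ denotes a quantity tending uniformly to zero as $\delta\to0$, with $\eta$ and $\gamma$ fixed.

\subsection{The profile of the handle}
Let $N$ be a large integer and $\gamma=1/(N-1)$. For $\Re w\geq0$, $w\neq0$, define
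\[
G(w)=w\prod_{j=1}^N\Big(\frac{w}{w+\delta^j}\Big)^\gamma,\qquad b=\frac{GG''}{(G')^2}.
\]
As $|w|$ decreases, $G$ changes gradually from $w$ to a multiple of $w^{2+\gamma}$. Put $\rho_0=\delta^{1/5}$ and $\rho_1=\delta^{3/2}$.

\begin{lemma}\label{G}
For small $\delta$ the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $|G|\leq|w|$, $|G'|\asymp|G|/|w|$, and $|G^{(l)}|\leq C|G||w|^{-l}$ for $l\leq4$. The number $b$ lies within $O(\gamma)$ of the interval $[0,\frac12]$.
\item $|\arg w|\leq|\arg G|\leq(2+\gamma)|\arg w|$. Where $\Re G\geq0$, we have $\Re G'\geq\frac12|G'|$.
\item If $|w|\geq\rho_1/2$, then $b=O(\gamma)$ and $G'=s^{-1}(1+O(\gamma))$, where $s=|1+\delta/w|^\gamma\geq1$. If $|w|\leq\rho_1$, then $G'=o(1)$.
\item If $\rho_0\leq|w|\leq3\rho_0$, then $|(G-w)^{(l)}|\leq C\delta\rho_0^{-l}$ for $l\leq4$.
\item There is $0<t\leq\delta^{N+1}$ such that $r^2:=G(t)\leq\delta t^2$. For $|w|\leq3t$ we have $G(w)=r^2(w/t)^{2+\gamma}(1+o(1))$.
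\end{enumerate}
\end{lemma}

\begin{proof}
Let
\[
a=\frac{wG'}{G}=1+\gamma\sum_{j=1}^N\frac{\delta^j}{w+\delta^j},\qquad\text{so that}\qquad b=1-\frac1a+\frac{wa'}{a^2}.
\]
Each term of the sum, and its first few derivatives with respect to $\log w$, is bounded. For a given $w$, all terms but at most one are within $o(1)$ of $0$ or $1$, and have $\log w$-derivatives $o(1)$. Hence $a$ lies within $O(\gamma)$ of $[1,2]$, and its $\log w$-derivatives are $O(\gamma)$. This proves (i).

The argument of $w/(w+\delta^j)$ lies between $0$ and $\arg w$, which gives the first part of (ii). If $\Re G\geq0$, it follows that $|\arg G|\leq\pi/2$ and $|\arg(G/w)|\leq\pi/4+O(\gamma)$. Since $G'=aG/w$, we get the second part.

If $|w|\geq\rho_1/2$, the factors with $j\geq2$ are $1+o(1)$ and $a=1+O(\gamma)$. If $|w|\leq\rho_1$, then $|G/w|\leq\delta^{\gamma/2}$. This proves (iii). Statement (iv) follows from $G/w=1+O(\delta/|w|)$. For (v), note that when $|w|\leq3\delta^{N+1}$, $G$ is a constant multiple of $w^{2+\gamma}(1+O(\delta))$, so $G(t)/t^2\to0$ as $t\to0$.
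\end{proof}

\subsection{The new domain}
Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[3,\infty)$. On $\Omega=\{\Re w\geq0,\ t\leq|w|\leq3\rho_0\}$ define
\[
u=\begin{cases}
r^2+\chi(|w|/t)\,(\Re G-r^2),& t\leq|w|\leq3t,\\
\Re G,& 3t\leq|w|\leq\rho_0,\\
\Re G+\chi(1+|w|/\rho_0)\,(\Re w-\Re G),&\rho_0\leq|w|\leq3\rho_0 .
\end{cases}
\]
Let $W'$ be the union of three sets:
\begin{itemize}
\item the domain $W$, with the part near $\Lambda$ where $|w|<2\rho_0$ removed;
\item the set $\Omega\cap\{\Phi_0\leq u\}$;
\item the tube $\{\Phi_0\leq r^2\}$ over the part $D\cup\{0\leq w\leq3t/2\}$ of $L$.
\end{itemize}
On the tube we put $u=r^2$. The three sets match on their overlaps, because $u=\Re w$ for $|w|\geq2\rho_0$, while $u=r^2$ for $|w|\leq2t$ and $r=o(t)$. The second set does not meet $\{\Re w=0\}$. Indeed, on $\Omega\cap\{\Re w=0\}$ we have $\Phi_0\geq c|w|^2$ by \eqref{taylor}, whereas $u\leq Cr^2$ if $|w|\leq3t$, and $u\leq0$ otherwise by Lemma \ref{G}(ii).

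Thus $M'=\partial W'$ is the zero set of a smooth function $\Psi$ defined near it, equal to $\Phi_0-u$ on the last two pieces and to $\Phi$ on the first. The part of $M$ which has been changed lies within $O(\sqrt{\rho_0})$ of $\Lambda$, hence in $U$ for small $\delta$. We shall see below that $d\Psi\neq0$ and that $\Psi$ is strictly plurisubharmonic along $M'$.

To identify $W'$, use the Morse--Bott lemma to write a neighborhood of $\Lambda$ as an interval times a vector bundle over $\Lambda$, with coordinates $(x,n)$ such that $\Phi_0=|n|^2$ and $x=w$ on $L$. Then $\partial_xw=1+O(d)$. On the modified part of $M'$ we have $d\geq r$, and $\partial_xu>0$ wherever $d>r$. This follows from Lemma \ref{G}(ii) and (iv) when $|w|\geq3t$, and from Lemma \ref{G}(v) when $|w|\leq3t$, since $w$ is then nearly real. So near $\Lambda$ the domain $W'$ is the union of $\{|n|\leq r\}$ and a set of the form $\{|n|>r,\ x\geq x_0(n)\}$. Since $W$ has the form $\{x\geq x_1(n)\}$, sliding along the $x$-lines shows that $W'$ is isotopic to $W$ with a handle attached along $D$.

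\subsection{The curvature}\label{curv}
We compute the curvature $R$ of $(M',i\db\Psi)$ by Proposition \ref{gauss}, and denote that of $(M,\theta)$ by $R^M$. We divide $M'$ into four zones:
\begin{itemize}
\item zone 0 consists of the unchanged part and the part in $\Omega$ where $|w|\geq\rho_0$;
\item zone 1 is the part in $\Omega$ where $\rho_1\leq|w|\leq\rho_0$;
\item zone 2 is the part in $\Omega$ where $3t\leq|w|\leq\rho_1$;
\item zone 3 is the rest, which includes the tube.
\end{itemize}
In zone 0, Lemma \ref{G}(iv) shows that $\Psi-\Phi=o(1)$ in $C^4$. Hence $R-\kappa I\in\cC$ there.

In zones 1 and 2 we have
\begin{equation}\label{dG}
d^2=\Re G\leq|G|\leq|w|=o(1).
\end{equation}
So $\db w$ and its derivatives are $O(|w|^j)$ for every $j$. The functions $G^{\pm1}$, $(G')^{\pm1}$ and their derivatives are bounded by fixed negative powers of $|w|$. We may therefore treat $w$ as holomorphic, with negligible errors. In particular the metrics defined by $\Psi$ and $\Phi_0$ agree up to $o(1)$ in $C^2$, and $K$ is bounded. Moreover
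\begin{equation}\label{grad}
\partial\Psi=\partial\Phi_0-\tfrac12G'\partial w .
\end{equation}

\begin{lemma}\label{tau}
In zones 1 and 2 we have $\tau^{-1}\asymp|G|+|G'|^2$, and for unit vectors $X\in H$,
\begin{equation}\label{B}
B(X,X)=-(1-G')\,X'\cdot X'+G'\,\nabla^2\Phi(X,X)-\frac{2b}{G}\,\ell(X)^2+o(1).
\end{equation}
\end{lemma}

\begin{proof}
The upper bound for $\tau^{-1}=|\partial\Psi|^2$ follows from \eqref{dG} and \eqref{grad}. For the lower bound, note that $\ell(e_1)$ is purely imaginary and $d^2\leq C|w||G'|$. So \eqref{taylor} and Lemma \ref{G}(ii) give $|\Re\partial\Psi(e_1)|\geq c|G'|$. Then \eqref{grad} also gives $d\leq C|\partial\Psi|$. If $|\arg G|\leq\pi/4$, then $|G|\leq2d^2$. Otherwise $|\arg w|\geq\pi/12$, so $|w|\leq C|\Im w|\leq Cd$ and $|G|\leq Cd|G'|$. In both cases $|G|\leq C|\partial\Psi|^2$.

Next, up to negligible errors,
\[
\nabla^2\Psi=\nabla^2\Phi_0-\tfrac12G'\nabla^2w-\tfrac12G''\,\partial w\otimes\partial w,\qquad
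\tfrac12\nabla^2w=\nabla^2\Phi_0-\nabla^2\Phi .
\]
For $X\in H$ we have $\partial w(X)=2\partial\Phi_0(X)/G'$ by \eqref{grad}. Substituting this and using \eqref{taylor} and \eqref{dG}, we obtain \eqref{B}.
\end{proof}

\emph{Zone 1.} The following computation is valid for $\rho_1/2\leq|w|\leq\rho_0$. By Lemma \ref{G}(iii),
\[
d^2/|G'|^2\leq C|w|/|G'|\leq C|w+\delta|=o(1).
\]
So by \eqref{grad} the hyperplane $H$ is within $o(1)$ of the space $T^{1,0}M=\ker dz_1$ at a nearby point of $\Lambda$. At that point let $\tau_0=|\partial\Phi|^{-2}$, and let $B_0$ be the restriction of $-X'\cdot X'$ to $\ker dz_1$. It has rank $k-1$ and norm at most $1$. Lemma \ref{G}(iii) and \eqref{B} give
\begin{equation}\label{z1}
\tau=\tau_0s^2(1+O(\gamma)),\qquad B=(1-s^{-1})B_0+s^{-1}B_\Phi+O(\gamma).
\end{equation}
We apply Proposition \ref{gauss} to both $M'$ and $M$ and subtract. Their terms $K|_H$ agree up to $o(1)$. With $\sigma^2=(s-1)/(s+1)\in[0,1]$, the result is
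\[
\frac{R-\kappa I}{s^2}=\frac1{s^2}\,(R^M-\kappa I)+\Big(1-\frac1{s^2}\Big)\,\tau_0\,(R_{\sigma B_0}+E)+O(\gamma).
\]
Here $E$ comes from the cross terms between $B_0$ and $B_\Phi$, and $|E|\leq C_m\|B_\Phi\|$ with $C_m$ depending only on $m$.

In both cases (a) and (b), the tensors $R_{\sigma B_0}$ lie in a compact subset of $\cC$ independent of $\Phi$; in case (b) this is because $B_0$ has rank at most $1$. The smallness we required of $B_\Phi$ is that $R_{\sigma B_0}+E$ also stay in a compact subset of $\cC$. Up to $O(\gamma)$, the right side is then a convex combination of elements of a fixed compact subset of $\cC$. Therefore $R-\kappa I\in\cC$ in zone 1 if $\gamma$ is small.

\medskip
\emph{Zone 2.} Here $G$ and $G'$ are $o(1)$, so $\tau\to\infty$. Consider the model whose point is $P/\sqrt{|G|}$, rescaled by a factor $1+o(1)$ so that $q$ equals $\Re\zeta$ at it, whose parameter $b$ is the point of $[0,\frac12]$ nearest to $b(w)$, and for which
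\[
\zeta=\frac{G}{|G|},\qquad (\mu,\mu')=\frac{\big(\sqrt{|G|},\ c_0G'/2\big)}{(|G|+|G'|^2)^{1/2}} .
\]
By \eqref{grad}, its covector $\nu$ is $(|G|+|G'|^2)^{-1/2}\partial\Psi+o(1)$. So $|\nu|\geq c$ by Lemma \ref{tau}, and these models lie in a compact family independent of the parameters. Let $\widehat B$ denote the form \eqref{model} of the model. By \eqref{B} and Proposition \ref{gauss},
\begin{equation}\label{z2}
\tau^{-1}R=R_{\widehat B}+O(\gamma)+o(1).
\end{equation}

\emph{Zone 3.} Here $r^2\leq d^2=u\leq Cr^2$, and the derivatives of $u$ of order $l=1,\dots,4$ are $O(r^2t^{-l})=o(r^{2-l})$. Hence the metric of $\Psi$ is within $o(1)$ of that of $\Phi_0$, and
\[
K=o(r^{-2}),\qquad \partial\Psi=\ell+o(r),\qquad \tau\asymp r^{-2},\qquad B(X,X)=-X'\cdot X'+o(1).
\]
So \eqref{z2} holds again, for the model with point $P/\sqrt{q(P)}$ and with $\zeta=1$, $b=0$, $(\mu,\mu')=(1,0)$.

\medskip
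In case (a), and in case (b) with $k=1$, Lemma \ref{alg} shows that the tensors $R_{\widehat B}$ lie in a compact subset of $\cC$. Since $\tau\to\infty$ in zones 2 and 3, \eqref{z2} gives $R-\kappa I\in\cC$ there when $\gamma$ and then $\delta$ are small. In these cases the theorem holds with $\theta'=i\db\Psi|_{M'}$.

\subsection{Handles of index two}
It remains to treat case (b) with $k=2$, where $R_{\widehat B}$ is only nonnegative. Choose a smooth field $S$ of nonzero nonnegative quadratic forms on $TL$ such that $S(y)=y_2^2$ near $\Lambda$, in the coordinates of Lemma \ref{nf}(iii). Define $h$ near $L$ by $h(\exp_pP)=S_p(y)$. Then
\begin{equation}\label{h}
0\leq h\leq Cd^2,\qquad |dh|\leq C\sqrt h,\qquad \partial\db h=\tfrac12S+O(d).
\end{equation}
Define a weight $\varphi$ by $\varphi=r^{-2}$ on the tube, by
\[
\varphi=\frac{1-\chi(3|w|/\rho_1)}{r^2+\chi(|w|/t)\,\big(|G|+|G'|^2-r^2\big)}
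\]
on $\Omega$, and by $\varphi=0$ on the rest of $M'$. We set
\[
f=-\eta\,\varphi h,\qquad \theta'=e^{2f}\,i\db\Psi|_{M'} .
\]
Nothing changes in zones 0 and 1. In zones 2 and 3 we have $0\leq\varphi\leq C\tau$, and $\varphi\geq c\tau$ except in the part of zone 2 where $|w|\geq2\rho_1/3$.

Put $\varrho^2=|G|$ in zone 2 and $\varrho=r$ in zone 3, so that $d\leq C\varrho$ and $\tau\leq C\varrho^{-2}$. We claim that for unit vectors $X\in H$,
\begin{equation}\label{phi}
|X\varphi|\leq C\tau/\varrho,\qquad |\partial\db\varphi(X,\overline X)|+|\xi\varphi|\leq C\tau/\varrho^2 .
\end{equation}
In zone 3 this holds because the derivatives of $\varphi$ of order $l$ are $O(\tau t^{-l})$ and $|\xi|\leq C/r$. In zone 2, $\varphi$ is a function of $w$ and $\overline w$ whose derivatives of order $l\leq2$ in these variables are $O(\tau|w|^{-l})$. By \eqref{grad}, Lemma \ref{G}(i) and Lemma \ref{tau},
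\[
|\partial w(X)|\leq C\varrho/|G'|\leq C|w|/\varrho,\qquad |\xi|\leq C/|G'|\leq C|w|/\varrho^2 .
\]
This proves \eqref{phi}.

From \eqref{h}, \eqref{phi} and $|\xi|\leq C/\varrho$, the quantities in Proposition \ref{conf} satisfy
\[
F=-\eta\varphi S+O\big(\eta\tau\sqrt h/\varrho\big)+o(\tau),\qquad |\partial_bf|^2\leq C\eta^2\tau,\qquad |f|\leq C\eta .
\]
Let $\widehat y$ be the $y$-component of the point of the model. Then $\sqrt h/\varrho\leq C\sqrt{S(\widehat y)}$. Combining this with \eqref{z2}, we find for $|v|=1$ that
\begin{equation}\label{last}
\frac{e^{2f}}{\tau}R'(v)\geq R_{\widehat B}(v)+\eta\Big(\frac{4\varphi}{\tau}S[v]-C\sqrt{S(\widehat y)}-C\eta\Big)-C\gamma-o(1).
\end{equation}

In the part of zone 2 where $|w|\geq2\rho_1/3$, the form $B$ is within $O(\gamma)$ of the rank one form $B_0$, by \eqref{z1}. Hence $R_{\widehat B}(v)\geq1-C\gamma$, and the right side of \eqref{last} is at least $\frac12$ when $\eta$ and $\gamma$ are small. In the rest of zones 2 and 3 we have $\varphi\geq c\tau$, and Lemma \ref{gain} applies, since $S(y)=y_2^2$ in zone 2 and $\mu'=0$ in zone 3. We fix $\eta$ as in that lemma, then $\gamma$ so that $C\gamma\leq c_\eta/3$, and finally $\delta$. The right side of \eqref{last} is then at least $c_\eta/3$.

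Since $f$ is bounded and $\tau\to\infty$ in zones 2 and 3 as $\delta\to0$, we conclude that $R'>\kappa I$ on all of $M'$. Theorem \ref{main} is proved. \qed

\begin{thebibliography}{CCKL}
\bibitem[CY]{CY} J. S. Case and P. Yang, \emph{The Lichnerowicz--Obata theorem for the Kohn Laplacian in three dimensions}, Adv. Math. \textbf{381} (2021).
\bibitem[CCKL]{CCKL} D.-C. Chang, S.-C. Chang, T.-J. Kuo and C. Lin, \emph{On the CR analogue of Frankel conjecture and a smooth representative of the first Kohn--Rossi cohomology group}, preprint, 2019.
\bibitem[CW]{CW} S.-C. Chang and C.-T. Wu, \emph{On the CR Obata theorem for Kohn Laplacian in a closed pseudohermitian manifold}, preprint.
\bibitem[CCY]{CCY} S. Chanillo, H.-L. Chiu and P. Yang, \emph{Embeddability for 3-dimensional Cauchy--Riemann manifolds and CR Yamabe invariants}, Duke Math. J. \textbf{161} (2012), 2909--2921.
\bibitem[CCH]{CCH} J.-H. Cheng, H.-L. Chiu and P. T. Ho, \emph{Connected sum of CR manifolds with positive CR Yamabe constant}, J. Geom. Anal. \textbf{31} (2021).
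\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.
\bibitem[Di]{Di} G. Dietrich, \emph{Contact structures, CR Yamabe invariant, and connected sum}, arXiv:1812.01506.
\bibitem[E]{E} Y. Eliashberg, \emph{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. \textbf{1} (1990), 29--46.
\bibitem[FS]{FS} F. Forstneri\v{c} and M. Slapar, \emph{Stein structures and holomorphic mappings}, Math. Z. \textbf{256} (2007), 615--646.
\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980), 423--434.
\bibitem[HS]{HS} W. He and S. Sun, \emph{Frankel conjecture and Sasaki geometry}, Adv. Math. \textbf{291} (2016), 912--960.
\bibitem[Ho]{Ho} S. Hoelzel, \emph{Surgery stable curvature conditions}, Math. Ann. \textbf{365} (2016), 13--47.
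\bibitem[HW]{HW} L. H\"ormander and J. Wermer, \emph{Uniform approximation on compact sets in $\C^n$}, Math. Scand. \textbf{23} (1968), 5--21.
\bibitem[Lee]{Lee} J. M. Lee, \emph{Pseudo-Einstein structures on CR manifolds}, Amer. J. Math. \textbf{110} (1988), 157--178.
\bibitem[LSW]{LSW} S.-Y. Li, D. N. Son and X. Wang, \emph{A new characterization of the CR sphere and the sharp eigenvalue estimate for the Kohn Laplacian}, Adv. Math. \textbf{281} (2015), 1285--1305.
\bibitem[Mo]{Mo} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979), 593--606.
\bibitem[ScY]{ScY} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.
\bibitem[SY]{SY} Y.-T. Siu and S.-T. Yau, \emph{Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. \textbf{59} (1980), 189--204.
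\bibitem[So]{So} D. N. Son, \emph{Semi-isometric CR immersions of CR manifolds into K\"ahler manifolds and applications}, preprint, 2019.
\bibitem[Wa]{Wa} W. Wang, \emph{Canonical contact forms on spherical CR manifolds}, J. Eur. Math. Soc. \textbf{5} (2003), 245--273.
\bibitem[We]{We} S. M. Webster, \emph{Pseudo-Hermitian structures on a real hypersurface}, J. Differential Geom. \textbf{13} (1978), 25--41.
\end{thebibliography}
\end{document}
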